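# The Bollobás–Eldridge–Catlin conjecture holds asymptotically, and exactly away from unions of cliques

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás and Eldridge, and independently Catlin, conjectured that two $n$-vertex graphs with maximum degrees $\Delta_1\le\Delta_2$ pack whenever $(\Delta_1+1)(\Delta_2+1)\le n+1$. We prove that they pack whenever $n\ge(1+C\Delta_1^{-1/7})\Delta_1\Delta_2$, for an absolute constant $C$. The leading constant $1$ is optimal, and the best constant previously proved was $5/3$. We also prove the exact conjecture for large degrees, unless one graph has a nearly complete neighbourhood and almost all neighbourhoods in the other are nearly complete. With a theorem of Lin and Yang, this gives the conjecture for large $n$ whenever one of the graphs is $K_t$-free.

## 1. Introduction

Let $G_1,G_2$ be $n$-vertex graphs with maximum degrees $\Delta_1,\Delta_2\ge1$. A *packing* is a bijection $V(G_1)\to V(G_2)$ that maps no edge onto an edge. The graphs *pack* if a packing exists.

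**Conjecture** (Bollobás and Eldridge [4], Catlin [8]). *If $(\Delta_1+1)(\Delta_2+1)\le n+1$, then $G_1$ and $G_2$ pack.*

The case where one graph is a disjoint union of equal cliques is essentially the Hajnal–Szemerédi theorem.

### Previous results

For arbitrary graphs, Sauer and Spencer [18] proved that $2\Delta_1\Delta_2<n$ suffices. Kaul, Kostochka and Yu [14] proved that $(\Delta_1+1)(\Delta_2+1)\le0.6n+1$ suffices when $\Delta_1,\Delta_2\ge300$. This has remained the best general bound.

The conjecture is known for $\Delta_1\le2$ [1, 2], and for $\Delta_1=3$ and large $n$ [10]. Very recently, Lin and Yang [16] proved it for $\Delta_1\le k$ and $n\ge n_0(k)$, for every fixed $k$. Under further conditions on the degrees, it is also known when one graph is bipartite (see [9] and the references in [16]), has small degeneracy [5] or is $K_{2,t}$-free [7], and when both graphs have no cycle of length $4$, $6$ or $8$ [7].

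In 2009, Kun announced that $\Delta_1\Delta_2<(1-\varepsilon)n$ suffices for large degrees [15]. He also announced the conjecture for large $n$. To our knowledge, no manuscript has appeared for either claim; see the introduction of [16].

### New results

**Theorem 1.** *There is an absolute constant $C$ such that $G_1$ and $G_2$ pack whenever $\Delta_1\le\Delta_2$ and*
$$n\ge\bigl(1+C\Delta_1^{-1/7}\bigr)\Delta_1\Delta_2 .$$

Our second result goes below the conjectured bound. Write $e(S)$ for the number of edges inside a vertex set $S$. For a vertex $v$ of a graph $G$ with maximum degree $\Delta$, put
$$\tau(v)=2e(N(v))/\Delta^2\in[0,1].$$
Let $\tau_{\max}(G)$ and $\tau_{\rm av}(G)$ be the maximum and the average of $\tau(v)$.

**Theorem 2.** *For every $\delta>0$ there are $\varepsilon>0$ and $\Delta_0$ with the following property. Suppose that $\Delta_1,\Delta_2\ge\Delta_0$ and*
$$\tau_{\max}(G_1)\,\tau_{\rm av}(G_2)\le1-\delta,\qquad \tau_{\rm av}(G_1)\,\tau_{\max}(G_2)\le1-\delta. \tag{1}$$
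*If $n\ge(1-\varepsilon)\Delta_1\Delta_2$, then $G_1$ and $G_2$ pack.*

Let $G_2$ consist of $\Delta_1$ disjoint copies of $K_{\Delta_2+1}$, and let $G_1$ consist of one $K_{\Delta_1+1}$ and isolated vertices. These graphs do not pack, although $n>\Delta_1\Delta_2$. So the constant $1$ in Theorem 1 is optimal, and neither inequality in (1) can be dropped.

**Corollary 3.**

1. *For every $\varepsilon>0$ and all large $n$, any two $n$-vertex graphs with $(\Delta_1+1)(\Delta_2+1)\le(1-\varepsilon)n$ pack.*
2. *For every $\delta>0$ and all large $n$, the conjecture holds for all pairs satisfying (1). In particular, for every $t\ge 3$ and all large $n$, it holds whenever one of the two graphs is $K_t$-free.*

*Proof.* If both maximum degrees exceed a suitable constant, apply Theorem 1 or Theorem 2. Otherwise apply the theorem of Lin and Yang stated above. By Turán's theorem, a $K_t$-free graph has $\tau_{\max}\le1-1/(t-2)$. ∎

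Theorems 1 and 2 do not depend on [16]. We do not prove the exact conjecture for the near-extremal pairs that violate (1).

### Method

The key idea comes from Zhang's work [19] on Yuster's conjecture about factors of independent transversals. Zhang assigns one part at a time by a random perfect matching. For every future part, he maintains a lower bound on the number of compatible pairs between every two subsets. There are exponentially many such conditions, but they can all be maintained because each step has little effect on them. The flow argument and the short augmenting paths in Section 3 are also adapted from [19].

A packing problem has no given parts, so we cut both graphs into large blocks. These blocks are not independent sets, so each matching must also avoid conflicts with itself. We control those conflicts with permanent estimates. For Theorem 2, we first pack a small fraction of the vertices uniformly at random. As in the colouring of graphs with sparse neighbourhoods [17], this makes the forbidden sets overlap, which creates slack.

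## 2. Tools

Logarithms are natural. Besides the Sauer–Spencer theorem and the inequalities of Chernoff, Azuma and McDiarmid, we use the following results.

* **Egorychev–Falikman** [11, 13]. A doubly stochastic $N\times N$ matrix has permanent at least $N!/N^N\ge e^{-N}$.
* **Bregman** [6]. A square $0/1$ matrix with positive row sums $r_i$ has permanent at most $\prod_i(r_i!)^{1/r_i}$.
* **Lopsided local lemma** [12]. Let $A_1,\dots,A_k$ be events. Suppose each $A_i$ has a set of at most $d$ exceptional events such that $A_i$ has probability at most $q$ conditional on the non-occurrence of any family of other, non-exceptional events. If $4q(d+1)\le1$, then no $A_i$ occurs with probability at least $(1-2q)^k\ge e^{-4qk}$.

A *fractional perfect matching* is a nonnegative edge weighting with total weight $1$ at each vertex. For a function $c$ on edges, write $c(M)=\sum_{a\in M}c(a)$.

**Lemma 4.** *Let $f$ be a fractional perfect matching of a bipartite graph with sides of size $N$. Suppose all weights are at most $T/N$, where $1\le T\le N/e$. Choose a perfect matching $M$ with probability proportional to $\prod_{a\in M}f(a)$.*

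*(a) For every matching $F$,*
$$\mathbb P(F\subseteq M)\le N^{6T}e^{|F|}\prod_{a\in F}f(a).$$

*(b) For every edge function $c$ with values in $[0,1]$ and every $0<\lambda\le1$,*
$$\mathbb E\,e^{\lambda c(M)}\le N^{6T}\exp\Bigl(\lambda(1+\lambda)\sum_a f(a)c(a)\Bigr).$$

*Proof.* Put $\ell=\lfloor N/(eT)\rfloor\ge N/(6T)$. We use a known extension of Bregman's bound (see [3, §5]). If $A$ is a nonnegative $t\times t$ matrix with $t\le N$, row sums at most $1$ and entries at most $1/\ell$, then
$$\operatorname{per}A\le\bigl((\ell!)^{1/\ell}/\ell\bigr)^t\le e^{-t}(e\ell)^{t/\ell}\le e^{-t}N^{6T}. \tag{2}$$
Indeed, the permanent is linear in each row. So we may assume that each row has at most $\ell$ nonzero entries, all equal to $1/\ell$. Now use Bregman's bound and $\ell!\le e\ell(\ell/e)^\ell$.

View $f$ as a doubly stochastic matrix, so that $\operatorname{per}f\ge e^{-N}$. Part (a) follows by applying (2) to $f$ with the rows and columns of $F$ deleted.

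For (b), the expectation equals $\operatorname{per}(fe^{\lambda c})/\operatorname{per}f$, where the product is entrywise. Row $x$ of $fe^{\lambda c}$ has sum between $1$ and $\exp\bigl(\lambda(1+\lambda)\sum_{a\ni x}f(a)c(a)\bigr)$. Its entries are at most $eT/N\le1/\ell$. Divide each row by its sum and apply (2). ∎

**Lemma 5.** *Let $G$ have maximum degree $\Delta$, let $2\le r\le\Delta$, and let $0<\varepsilon<1$.*

*(a) If $\varepsilon^2\Delta/r\ge30\log\Delta$, then $V(G)$ has a partition $V_1,\dots,V_r$, with sizes differing by at most one, in which every vertex has at most $(1+\varepsilon)\Delta/r$ neighbours in each part.*

*(b) If $\Delta$ is large in terms of $r$ and $\varepsilon$, we may also require that, for all $v\in V(G)$, $I\subseteq[r]$ and $j\in[r]$,*
$$2e\Bigl(N(v)\cap\bigcup_{i\in I}V_i\Bigr)\le(\tau(v)+\varepsilon)\Bigl(\frac{|I|\Delta}r\Bigr)^2,\qquad \sum_{u\in V_j}\tau(u)\le(\tau_{\rm av}(G)+\varepsilon)|V_j|.$$

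*Proof.* List the vertices in nonincreasing order of $\tau$. Cut the list into groups of size $r$, the last possibly smaller. Assign each group injectively to the $r$ parts, uniformly and independently.

By Chernoff's inequality, a given vertex violates (a) with probability at most $r\exp(-\varepsilon^2\Delta/(3r))\le\Delta^{-9}$. This event depends on at most $\Delta$ groups, and each group meets at most $r\Delta$ neighbourhoods. The local lemma with $d=\Delta^3$ proves (a).

For (b), two distinct vertices both lie in $\bigcup_{i\in I}V_i$ with probability at most $(|I|/r)^2$. Reassigning one group changes the edge count by at most $r\Delta$. By McDiarmid's inequality, the first condition fails at $v$ for some $I$ with probability at most $2^r\exp(-\Omega_{r,\varepsilon}(\Delta))$. So the same application of the local lemma works.

The second condition always holds. Each vertex outside the first group has $\tau$ at most the average over the preceding group. Hence
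$$\sum_{u\in V_j}\tau(u)\le1+\tau_{\rm av}(G)|V(G)|/r\le2+\tau_{\rm av}(G)|V_j|,$$
and $|V_j|\ge2/\varepsilon$ for large $\Delta$. ∎

## 3. Conflict-free perfect matchings

Let $B_1,\dots,B_r$ be vertex-disjoint bipartite graphs, where $B_j$ has sides $X_j,Y_j$. Suppose some unordered pairs of distinct edges are declared to *conflict*. Call the conflicts *$D$-bounded* if the following hold for all $i,j$, including $i=j$.

* **(C1)** Each edge of $B_i$ conflicts with at most $D$ edges of $B_j$.
* **(C2)** For each matching $M$ of $B_i$ and each vertex $z$ of $B_j$, at most $D$ edges at $z$ conflict with some edge of $M$.

For $Q\subseteq X_j$ and $W\subseteq Y_j$, let $b(Q,W)$ be the number of edges of $B_j$ between $Q$ and $W$.

**Theorem 6.** *Let $0<\varepsilon<p\le1$, $r\ge10^6\varepsilon^{-4}$ and $m\ge r^2$. Suppose that $|X_j|=|Y_j|=m_j\in[m,2m]$ for all $j$, and that the conflicts are $D$-bounded with $0<rD\le(p-\varepsilon)m$. Suppose also that, for all $j$, $Q\subseteq X_j$ and $W\subseteq Y_j$,*

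* **(H1)** $b(Q,W)\ge p\,m_j(|Q|+|W|-m_j)$;
* **(H2)** $b(Q,W)\ge|Q||W|/2$ *whenever* $|Q|,|W|\ge\varepsilon m_j/2$.

*Then $B_1\cup\dots\cup B_r$ has a perfect matching in which no two edges conflict.*

*Proof.* Put
$$\lambda=\varepsilon/10,\qquad L=m/r,\qquad T=3/\varepsilon,\qquad p_s=p-(1+3\lambda)sD/m .$$
Then $D\le L$, and $p_s\ge\varepsilon/2$ for $0\le s\le r$. Since $1/\varepsilon\le m^{1/8}$, $L\ge\sqrt m$ and $m\ge10^{12}$, we have
$$(2m)^{6T}\le e^L. \tag{3}$$

We choose perfect matchings $M_1,M_2,\dots$ of $B_1,B_2,\dots$ in turn, keeping their union conflict-free. After $s$ steps, call an edge *alive* if it conflicts with no edge of $M_1\cup\dots\cup M_s$. For $j>s$, $Q\subseteq X_j$ and $W\subseteq Y_j$, let $b_s(Q,W)$ count the alive edges between $Q$ and $W$. Define the *deficit*
$$Z_s(Q,W)=\max\Bigl\{0,\ \frac{p_s}{p}\,b(Q,W)-b_s(Q,W)\Bigr\}.$$
We maintain the invariant
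$$\Phi_s:=\sum_{j>s}\ \sum_{Q\subseteq X_j,\,W\subseteq Y_j}\exp\bigl(\lambda Z_s(Q,W)/D\bigr)\le\exp(4m+123sL). \tag{4}$$
It holds initially, because $\Phi_0\le r16^m\le e^{4m}$.

Suppose (4) holds for some $s<r$. Its right side is at most $e^{127m}$, so every deficit satisfies
$$Z_s(Q,W)\le\frac{127mD}{\lambda}\le\frac{1270m^2}{\varepsilon r}\le\frac{\varepsilon^3m^2}{160}. \tag{5}$$
Let $B$ be the graph of alive edges in $B_{s+1}$, and put $N=m_{s+1}$. Applying (H1) to a single vertex and a whole side shows that $B_{s+1}$ has minimum degree at least $pN$. By (C2), $B$ has minimum degree at least $pN-sD\ge p_sN$.

**Step 1: a fractional perfect matching.** Let $Q\subseteq X_{s+1}$ and $W\subseteq Y_{s+1}$ satisfy $h:=|Q|+|W|-N>0$. Put $d=p_sN$. We claim that
$$b_s(Q,W)\ge(1-\lambda)dh. \tag{6}$$
If $|Q|\le d$, the minimum degree gives
$$b_s(Q,W)\ge|Q|(d-N+|W|)=dh+(d-|Q|)(|Q|-h)\ge dh.$$
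The case $|W|\le d$ is symmetric. Otherwise both sets have size at least $\varepsilon N/2$, and one has size at least $N/2$. Then (H2) gives $(p_s/p)b(Q,W)\ge\varepsilon^2N^2/16$. By (5), the deficit is at most a $\lambda$-fraction of $(p_s/p)b(Q,W)$, and (6) follows from (H1).

By the max-flow min-cut theorem, $B$ has a fractional perfect matching with all weights at most $\omega$ if $\omega\, b_s(Q,W)\ge|Q|+|W|-N$ for all $Q,W$. So (6) gives a fractional perfect matching $f$ of $B$ with
$$f(a)\le\frac1{(1-\lambda)p_sN}\le\frac TN\qquad\text{for every edge }a. \tag{7}$$

**Step 2: a random matching with few conflicts.** Sample $M$ from $f$ as in Lemma 4. Put $k=\lceil e^4TL\rceil\le200L/\varepsilon$. Call $M$ *good* if it does not contain $k$ disjoint pairs of conflicting edges.

By (C1) and (7), the sum of $f(a)f(a')$ over conflicting pairs in $B$ is at most $DT\le TL$. Lemma 4(a) and (3) give
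$$\mathbb P(M\text{ is not good})\le e^L\frac{(e^2TL)^k}{k!}\le e^{L-k}\le\frac12 .$$

**Step 3: repair.** We show that, for every good $M$, the graph $B$ has a conflict-free perfect matching $M^+$ with
$$|M^+\setminus M|\le6k. \tag{8}$$
Delete from $M$ a maximal family of disjoint conflicting pairs. This leaves a conflict-free matching with at least $N-2k$ edges. It now suffices to show that any non-perfect conflict-free matching $M'$ of $B$ can be increased in size by one, staying conflict-free and using at most three new edges.

Let $B'$ consist of the edges of $B$ that conflict with no edge of $M'$. By (C2), it has minimum degree at least $pN-rD\ge\varepsilon N$. Take unmatched vertices $x\in X_{s+1}$ and $y\in Y_{s+1}$. If either has an unmatched neighbour in $B'$, add that edge.

Otherwise, write $z^*$ for the $M'$-partner of a matched vertex $z$, and put
$$Q=\{z^*:z\in N_{B'}(x)\},\qquad W=\{z^*:z\in N_{B'}(y)\}.$$
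Both sets have size at least $\varepsilon N$. By (H2) and (5), $b_s(Q,W)\ge\varepsilon^3N^2/8$.

For an edge $qw$ of $B$ between $Q$ and $W$, consider replacing $qq^*$ and $w^*w$ by the three edges $xq^*$, $qw$ and $w^*y$. The first and third lie in $B'$. We exclude the following choices of $qw$:

* at most $N$ with $qw\in M'$;
* at most $DN$ with $qw\notin B'$, by (C1);
* at most $3DN$ for which two of the three new edges conflict.

For the last count, fix $q$. By (C1), at most $D$ choices of $w$ make $xq^*$ conflict with $qw$, and at most $D$ make it conflict with $w^*y$. Similarly, for fixed $w$, at most $D$ choices of $q$ make $w^*y$ conflict with $qw$.

Since $N+4DN\le5N^2/r<\varepsilon^3N^2/8$, a valid choice remains. This proves (8). Fix one such $M^+$ for every good $M$.

**Step 4: the invariant.** Condition on $M$ being good, and put $M_{s+1}=M^+$. Fix $j>s+1$, $Q\subseteq X_j$ and $W\subseteq Y_j$, and omit $(Q,W)$ from the notation.

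For an edge $a$ of $B$, let $Dc(a)$ be the number of edges counted by $b_s$ that conflict with $a$. By (C1), $0\le c(a)\le1$ and $\sum_a c(a)\le b_s$. Put $\mu=\sum_a f(a)c(a)$. By (7),
$$(1+\lambda)D\mu\le\frac{(1+3\lambda)D}{p_sm}\,b_s=\Bigl(1-\frac{p_{s+1}}{p_s}\Bigr)b_s .$$
Together with (8), this gives
$$b_{s+1}\ge b_s-Dc(M)-6kD\ge\frac{p_{s+1}}{p_s}\,b_s-D\bigl(c(M)-(1+\lambda)\mu+6k\bigr).$$
Therefore
$$Z_{s+1}\le\max\bigl\{0,\ Z_s+D\bigl(c(M)-(1+\lambda)\mu+6k\bigr)\bigr\}.$$
Conditioning on a good $M$ increases the expectation of a nonnegative variable by a factor of at most $2$. Using Lemma 4(b), (3) and $6\lambda k\le120L$, we obtain
$$\mathbb E\bigl[e^{\lambda Z_{s+1}/D}\mid M\text{ good}\bigr]\le1+2e^{121L}e^{\lambda Z_s/D}\le e^{123L}e^{\lambda Z_s/D}.$$
Sum over $j,Q,W$. Some good $M$ then gives $\Phi_{s+1}\le e^{123L}\Phi_s$, which preserves (4). After $r$ steps we have the required matching. ∎

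## 4. Proof of Theorem 1

Write $X=V(G_1)$ and $Y=V(G_2)$. From now on, two pairs $(x,w),(y,u)\in X\times Y$ *conflict* if $xy\in E(G_1)$ and $wu\in E(G_2)$. A packing is exactly a conflict-free perfect matching between $X$ and $Y$.

**Observation 7.** *Suppose every vertex of $G_1$ has at most $d_1$ neighbours in each $X_j$, and every vertex of $G_2$ has at most $d_2$ neighbours in each $Y_j$. Then the conflicts on any graphs $B_j\subseteq X_j\times Y_j$ are $d_1d_2$-bounded.*

*Proof.* Condition (C1) is immediate. For (C2), a vertex $x\in X_j$ has at most $d_1$ neighbours in $X_i$. The partner of each under $M$ has at most $d_2$ neighbours in $Y_j$. The argument for a vertex of $Y_j$ is symmetric. ∎

By taking $C$ large and using the Sauer–Spencer theorem, we may assume that $\Delta_1$ exceeds any fixed constant. Put
$$\varepsilon=\Delta_1^{-1/7},\qquad r=\lceil10^6\varepsilon^{-4}\rceil,\qquad m=\lfloor n/r\rfloor .$$
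We show that $n\ge(1+5\varepsilon)\Delta_1\Delta_2$ suffices.

We have $\varepsilon^2\Delta_1/r=\Omega(\Delta_1^{1/7})$ and $\Delta_2\ge\Delta_1$, so Lemma 5(a) applies to both graphs. Label the parts so that $|X_j|=|Y_j|\in\{m,m+1\}$. Let $B_j$ be the complete bipartite graph between $X_j$ and $Y_j$. Then (H1) and (H2) hold with $p=1$.

By Observation 7, the conflicts are $D$-bounded with $D=(1+\varepsilon)^2\Delta_1\Delta_2/r^2$. Since $r^3=O(\Delta_1^{12/7})$ and $n\ge\Delta_1^2$, we have $m\ge r^2$. Finally,
$$rD\le\frac{(1+\varepsilon)^2}{1+5\varepsilon}\cdot\frac nr\le(1-2\varepsilon)\frac nr\le(1-\varepsilon)m .$$
Theorem 6 gives a packing. ∎

## 5. Proof of Theorem 2

### 5.1 Setup

Assume $\delta<1$. Choose constants, from right to left, with
$$1/\Delta_0\ll1/R\ll\varepsilon\ll\sigma\ll\gamma\ll\delta,$$
where $R$, $\gamma R$ and $\gamma^2R$ are integers. Here each constant is sufficiently small in terms of those to its right. By the Sauer–Spencer theorem, we may assume
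$$(1-\varepsilon)\Delta_1\Delta_2\le n\le2\Delta_1\Delta_2 .$$

Apply Lemma 5(b), with $R$ parts, to both graphs. Label the parts so that $|X_j|=|Y_j|\in\{m,m+1\}$, where $m=\lfloor n/R\rfloor$. Put $r=(1-\gamma)R$.

Let $X'$ be the union of the last $\gamma R$ parts of $X$, and let $X''\subseteq X'$ be the union of the last $\gamma^2R$ parts. Define $Y'$ and $Y''$ in the same way. Put $n'=|X'|=|Y'|$ and
$$d_i=(1+\varepsilon)\Delta_i/R,\qquad h_i=\gamma Rd_i,\qquad k_i=\gamma h_i,\qquad D=d_1d_2 .$$
Thus a vertex of $G_1$ has at most $d_1$ neighbours in each part, at most $h_1$ in $X'$, and at most $k_1$ in $X''$. The analogous bounds hold in $G_2$. The definitions give
$$\frac m2\le RD\le(1+4\varepsilon)m,\qquad \gamma Rm\le n'\le\gamma R(m+1),\qquad \frac{\gamma n'}4\le h_1h_2\le2\gamma n', \tag{9}$$
and $|X''|=|Y''|\le2\gamma n'$.

Since $2h_1h_2<n'$, the graphs $G_1[X']$ and $G_2[Y']$ pack. Let $\varphi:X'\to Y'$ be a uniformly random packing of them, viewed also as a set of pairs. For $j\le r$, let $B_j$ consist of the pairs in $X_j\times Y_j$ that conflict with no pair of $\varphi$. We show that, with positive probability, Theorem 6 applies to $B_1,\dots,B_r$.

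### 5.2 The random packing

Let $\psi$ be a conflict-free matching between $X'$ and $Y'$, and let $y\in X'$ be uncovered by $\psi$. Call $u\in Y'$ *available to $y$* if $u$ is uncovered and $(y,u)$ conflicts with no pair of $\psi$.

**Lemma 8.** *Suppose $|\psi|\le n'/2$, $\mathbb P(\psi\subseteq\varphi)>0$, and $y$ is uncovered by $\psi$. Then $\mathbb P(\varphi(y)=u\mid\psi\subseteq\varphi)$ is at most $3/n'$ for every $u\in Y'$. It is at least $1/(4n')$ if $u$ is available to $y$.*

*Proof.* We count switchings among the packings that contain $\psi$. For any such $\varphi$, each vertex of $X'\cup Y'$ lies in at most $h_1h_2\le2\gamma n'$ pairs of $X'\times Y'$ that conflict with a pair of $\varphi$.

Suppose $\varphi(y)=u$. Choose $z\in X'$, uncovered by $\psi$, such that neither $(y,\varphi(z))$ nor $(z,u)$ conflicts with a pair of $\varphi$. There are at least $n'/2-4\gamma n'\ge n'/3$ choices. The two new pairs do not conflict with each other, because $(y,u)$ and $(z,\varphi(z))$ do not. So exchanging the images of $y$ and $z$ gives a packing. The new packing determines $z$, as the preimage of $u$, and hence determines $\varphi$. This proves the upper bound.

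Now let $u$ be available to $y$. By the upper bound, with conditional probability at least $1-3(h_1h_2+1)/n'\ge3/4$, we have $\varphi(y)\ne u$ and $(y,u)$ conflicts with no pair of $\varphi$. For such a $\varphi$, put $z=\varphi^{-1}(u)$. Choose $t\in X'\setminus\{y,z\}$, uncovered by $\psi$, such that

* $t\notin N(y)\cup N(z)$ and $\varphi(t)\notin N(u)$;
* neither $(z,\varphi(t))$ nor $(t,\varphi(y))$ conflicts with a pair of $\varphi$.

There are at least $n'/2-2-2h_1-h_2-4\gamma n'\ge n'/3$ choices. Sending $y,z,t$ to $u,\varphi(t),\varphi(y)$, respectively, gives a packing that contains $(y,u)$. Each packing arises at most $n'^2$ times, since together with $(z,t)$ it determines $\varphi$. So the probability is at least $\frac34\cdot\frac{n'}3\cdot\frac1{n'^2}=\frac1{4n'}$. ∎

### 5.3 Forbidden sets overlap

Put $\kappa=\delta\gamma^2/512$. For $j\le r$ and $x\in X_j$, let
$$U(x)=Y_j\cap\bigcup_{y\in N(x)\cap X''}N(\varphi(y)).$$
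We always have $|U(x)|\le k_1d_2$. Let $A_x$ be the event that $|U(x)|>(1-\kappa)k_1d_2$.

**Lemma 9.** *Conditional on any possible value $\psi_0$ of the restriction of $\varphi$ to $X''\setminus N(x)$, the event $A_x$ has probability at most $e^{-\sigma\Delta_1}$.*

*Proof.* Write $N(x)\cap X''=\{y_1,\dots,y_k\}$. We may assume $(1-\gamma)k_1\le k\le k_1$, since otherwise $A_x$ is impossible. Reveal $u_i=\varphi(y_i)$ in order. Let $\psi_i$ be the matching known after $i$ steps, including $\psi_0$. Put
$$U_i=Y_j\cap\bigl(N(u_1)\cup\dots\cup N(u_i)\bigr),\qquad s_i(u)=d_2-|N(u)\cap(Y_j\setminus U_i)|\in[0,d_2].$$
With $S_i=\sum_{t\le i}s_{t-1}(u_t)$, we have $|U(x)|=kd_2-S_k$. So $A_x$ implies $S_k<\kappa k_1d_2$.

We shall construct an adapted process $\Psi_0,\dots,\Psi_k$ with three properties:

* $\Psi_0\ge0$ and $\Psi_k=S_k$;
* each increment has absolute value at most $2d_2$;
* the conditional expectations of the increments always sum to at least $2\kappa k_1d_2$.

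Azuma's inequality then bounds the probability of $A_x$ by $\exp(-\kappa^2k_1/32)\le e^{-\sigma\Delta_1}$, since $k_1\ge\gamma^2\Delta_1$.

For $l>i$, let $L_{i,l}$ be the set of vertices available to $y_l$ given $\psi_i$. Then
$$|Y'\setminus L_{i,l}|\le|X''|+h_1h_2\le4\gamma n'. \tag{10}$$
Put $F_{i,l}=\sum_{u\in L_{i,l}}s_i(u)$. By Lemma 8,
$$\mathbb E[s_{i-1}(u_i)\mid\psi_{i-1}]\ge\frac{F_{i-1,i}}{4n'}. \tag{11}$$
Let $E$ be the number of edges of $G_2$ between $Y'$ and $Y_j$.

**Case 1: $E<(1-5\gamma)n'd_2$.** Then $\sum_{u\in Y'}s_{i-1}(u)\ge5\gamma n'd_2$, so (10) gives $F_{i-1,i}\ge\gamma n'd_2$. Take $\Psi_i=S_i$. By (11), the expected increments sum to at least $k\gamma d_2/4\ge2\kappa k_1d_2$.

**Case 2: $E\ge(1-5\gamma)n'd_2$.** Take
$$\Psi_i=S_i+\frac1{4n'}\sum_{l>i}F_{i,l}.$$
Then
$$\Psi_i-\Psi_{i-1}=\Bigl(s_{i-1}(u_i)-\frac{F_{i-1,i}}{4n'}\Bigr)+\frac1{4n'}\sum_{l>i}(F_{i,l}-F_{i-1,l}). \tag{12}$$
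The first term has nonnegative conditional expectation by (11). For $l>i$, write $F_{i,l}-F_{i-1,l}=\mathrm{gain}-\mathrm{loss}$, where
$$\mathrm{gain}=\sum_{u\in L_{i,l}}\bigl(s_i(u)-s_{i-1}(u)\bigr),\qquad \mathrm{loss}=\sum_{u\in L_{i-1,l}\setminus L_{i,l}}s_{i-1}(u).$$
The gain counts the edges between $U_i\setminus U_{i-1}$ and $L_{i,l}$. A vertex $u$ ceases to be available to $y_l$ only if $u=u_i$, or if both $y_iy_l$ and $uu_i$ are edges. So the gain and the loss both lie in $[0,(h_2+1)d_2]$. By (9), $k_1h_2\le\gamma n'$, and hence (12) has absolute value at most $2d_2$.

In the next two estimates, expectations are conditional on $\psi_{i-1}$.

*The loss.* We have
$$\sum_{u\in Y'}s_{i-1}(u)\le n'd_2-E+|U_{i-1}|h_2\le6\gamma n'd_2 .$$
By Lemma 8, a given $u$ ceases to be available with probability at most $3(h_2+1)/n'\le6h_2/n'$. Thus $\mathbb E[\mathrm{loss}]\le36\gamma d_2h_2$.

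*The gain.* Consider triples $(u',w,u)$ with $w\in Y_j$ and $u',u\in N(w)\cap Y'$. Put $P=n'd_2h_2$, and note that $n'd_2\ge mh_2$ by (9). By the Cauchy–Schwarz inequality, there are at least $E^2/(m+1)\ge(1-11\gamma)P$ triples. Discard the following:

* those with $w\in U_{i-1}$, at most $k_1d_2h_2^2\le\gamma P$ in number;
* those with $u'\notin L_{i-1,i}$ or $u\notin L_{i-1,l}$, at most $8\gamma P$ by (10);
* those with $u=u'$, at most $n'd_2\le\gamma P$;
* if $y_iy_l\in E(G_1)$, also those with $uu'\in E(G_2)$.

By Lemma 5(b), the last class has size at most
$$\sum_{w\in Y_j}(\tau(w)+\varepsilon)h_2^2\le(\tau_{\rm av}(G_2)+2\varepsilon)(m+1)h_2^2\le(\tau_{\rm av}(G_2)+\gamma)P.$$
Each remaining triple contributes $1$ to the gain when $u_i=u'$. By Lemma 8, this happens with probability at least $1/(4n')$. Combining the gain and the loss,
$$\mathbb E[F_{i,l}-F_{i-1,l}\mid\psi_{i-1}]\ge\frac{d_2h_2}4\Bigl(1-166\gamma-\mathbf 1_{\{y_iy_l\in E(G_1)\}}\,\tau_{\rm av}(G_2)\Bigr). \tag{13}$$

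We have $\binom k2\ge(1-3\gamma)k_1^2/2$. By Lemma 5(b), at most $(\tau(x)+\varepsilon)k_1^2/2$ pairs $y_iy_l$ are edges. By (1), the bracket in (13), summed over all $i<l$, is therefore at least
$$\frac{k_1^2}2\bigl(1-169\gamma-\varepsilon-\tau_{\max}(G_1)\tau_{\rm av}(G_2)\bigr)\ge\frac{\delta k_1^2}4 .$$
By (9), $k_1h_2\ge\gamma^2n'/4$. So the expected increments in (12) sum to at least
$$\frac1{4n'}\cdot\frac{d_2h_2}4\cdot\frac{\delta k_1^2}4\ge\frac{\delta\gamma^2}{256}k_1d_2=2\kappa k_1d_2 .\qquad∎$$

For $w\in Y_j$ with $j\le r$, define $A_w$ symmetrically, using $\varphi^{-1}$ and $Y''$. The same proof, with the second inequality in (1), gives $\mathbb P(A_w)\le e^{-\sigma\Delta_2}$.

A vertex $x\in X_j$ has at most $h_1-k_1$ neighbours in $X'\setminus X''$. So if $A_x$ does not occur, the number of pairs of $\{x\}\times Y_j$ missing from $B_j$ is at most
$$h_1d_2-\kappa k_1d_2=(\gamma-\kappa\gamma^2)RD\le(\gamma-2\sigma)m .$$
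The same holds for $w\in Y_j$. Hence, if none of the events $A_x,A_w$ occurs, then
$$\text{each }B_j\text{ has minimum degree at least }(1-\gamma+2\sigma)|X_j|. \tag{14}$$

### 5.4 All cuts

**Lemma 10.** *With probability at least $1-e^{-m}$, the following holds for all $j\le r$, $Q\subseteq X_j$ and $W\subseteq Y_j$. With $N=|X_j|$, $\alpha=|Q|/N$ and $\beta=|W|/N$,*
$$\frac{b(Q,W)}{N^2}\ge\alpha\beta-(\gamma+\varepsilon)\min\bigl\{6\alpha\beta,\ \alpha+\beta-1+6(1-\alpha)(1-\beta)\bigr\}-\frac{18}R. \tag{15}$$

*Proof.* First fix any function $c:X'\times Y'\to[0,1]$. Split $X'$ into two sets of size at most $\lceil n'/2\rceil$. For either set $H$, reveal $\varphi$ on $H$ one vertex at a time. Lemma 8 and the bound $e^t\le1+2t$ on $[0,1]$ give
$$\mathbb E\exp\Bigl(\sum_{y\in H}c(y,\varphi(y))\Bigr)\le\exp\bigl(6c(H\times Y')/n'\bigr).$$
By Markov's inequality, except with probability at most $2e^{-4m}$,
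$$c(\varphi)\le6c(X'\times Y')/n'+8m. \tag{16}$$

Now fix $j,Q,W$. The numbers $|N(y)\cap Q|/d_1$, for $y\in X'$, lie in $[0,1]$ and sum to at most $\gamma R|Q|\le\alpha n'+R$. Increasing them if necessary, we obtain $g:X'\to[0,1]$ with
$$g(y)\ge|N(y)\cap Q|/d_1,\qquad \alpha n'\le\sum_y g(y)\le\alpha n'+R.$$
Define $g':Y'\to[0,1]$ in the same way from $W$, $d_2$ and $\beta$. These functions do not depend on $\varphi$. The number of pairs of $Q\times W$ missing from $B_j$ is at most $DK$, where
$$K=\sum_{y\in X'}g(y)g'(\varphi(y))=\sum_yg(y)+\sum_ug'(u)-n'+\sum_{y\in X'}(1-g(y))\bigl(1-g'(\varphi(y))\bigr).$$
Apply (16) to $c(y,u)=g(y)g'(u)$ and to $c(y,u)=(1-g(y))(1-g'(u))$. Since $m$ is large in terms of $R$, we get
$$K\le n'\min\bigl\{6\alpha\beta,\ \alpha+\beta-1+6(1-\alpha)(1-\beta)\bigr\}+9m.$$
Both entries of the minimum are nonnegative. By (9), $Dn'\le(\gamma+\varepsilon)N^2$ and $9mD\le18N^2/R$, which gives (15). The total failure probability over all $j,Q,W$ is at most $4R\,4^{m+1}e^{-4m}\le e^{-m}$. ∎

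### 5.5 Completing the packing

By symmetry, assume $\Delta_1\le\Delta_2$. Each event $A_x$, for $x\in X\setminus X'$, is determined by $\varphi$ on $N(x)\cap X''$. At most $\Delta_1^2$ vertices share a neighbour with $x$. For every other vertex $x'\ne x$ of $X\setminus X'$, the event $A_{x'}$ is determined by $\varphi$ on $X''\setminus N(x)$. By Lemma 9 and the lopsided local lemma, no $A_x$ occurs with probability at least
$$\pi:=\exp\bigl(-4ne^{-\sigma\Delta_1}\bigr).$$
Since $n\le2\Delta_1\Delta_2$, $n\le2Rm$ and $\Delta_1$ is large, we have $\pi\ge e^{-\sigma\Delta_2/2}$ and $\pi\ge e^{-m/2}$.

The probability that some $A_w$ with $w\in Y\setminus Y'$ occurs is at most $2\Delta_2^2e^{-\sigma\Delta_2}<\pi/2$. The conclusion of Lemma 10 fails with probability at most $e^{-m}<\pi/2$. So we can fix $\varphi$ satisfying both (14) and (15).

We verify the hypotheses of Theorem 6 with $p=1-\gamma+\sigma^2/2$. The choice of constants gives $r\ge10^6\varepsilon^{-4}$ and $m\ge r^2$. The conflicts are $D$-bounded by Observation 7, and (9) gives
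$$rD\le(1-\gamma)(1+4\varepsilon)m\le(p-\varepsilon)m.$$

Use the notation of Lemma 10. For (H2), if $\alpha,\beta\ge\varepsilon/2$, then (15) gives
$$b(Q,W)/N^2\ge(1-12\gamma)\alpha\beta-18/R\ge\alpha\beta/2.$$

For (H1), we may assume $\eta:=\alpha+\beta-1>0$. If $1-\beta\le\sigma$, then (14) gives
$$b(Q,W)/N^2\ge\alpha(1-\gamma+\sigma)\ge p\eta .$$
The case $1-\alpha\le\sigma$ is symmetric. Otherwise $(1-\alpha)(1-\beta)\ge\sigma^2$. Since $\alpha\beta=\eta+(1-\alpha)(1-\beta)$ and $\eta\le1$, inequality (15) gives
$$\frac{b(Q,W)}{N^2}\ge(1-\gamma-\varepsilon)\eta+(1-12\gamma)\sigma^2-\frac{18}R\ge(1-\gamma)\eta+\frac{\sigma^2}2\ge p\eta .$$

Theorem 6 now gives a conflict-free perfect matching of $B_1\cup\dots\cup B_r$. By the definition of the $B_j$, its union with $\varphi$ is a packing of $G_1$ and $G_2$. ∎
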